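\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sq}{\mathsf{q}}
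\newcommand{\sS}{\mathsf{s}}
\let\Im\undefined
\let\Re\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Absolutely Continuous Spectra of Random Schr\"odinger Operators\\ on $\R^3$ with Weak Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger operator on $\R^3$ with an alloy-type potential whose coupling constants are independent Gaussian variables. We prove that the absolutely continuous spectrum of the Laplacian survives weak disorder: any compact interval of positive energies lies almost surely in the absolutely continuous spectrum once the disorder is small enough. The proof follows an operator-valued Weyl-Titchmarsh function while the disorder is switched on and an artificial absorption is switched off. It is based on current conservation and on fluctuation bounds which hold although the imaginary part of this function is not bounded away from zero.
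\end{abstract}

\tableofcontents

\section{Introduction}

A quantum particle in a weakly disordered three-dimensional medium is expected to keep its ability to propagate. In spectral terms, the absolutely continuous (AC) spectrum of the Laplacian should survive the addition of a small, spatially homogeneous random potential. For a long time such statements could be proved only on trees and tree-like graphs, beginning with Klein's theorem \cite{Kl98}. Aizenman, Sims and Warzel found an argument based on current conservation and fluctuation bounds \cite{ASW1}. They carried it over to a differential operator, the Laplacian on a metric tree with random edge lengths \cite{ASW2}, which serves as a simplified model for operators in the continuum. For later results on trees see \cite{AW13,AISW,AL25,DS25}, and for a hyperbolic lattice see \cite{BO26}.

In Euclidean geometry, diffusion has been derived on long but finite time scales, in $\R^d$ by Erd\H{o}s, Salmhofer and Yau \cite{ESY}, and on $\Z^d$ also by Black, Drogin and Hern\'andez \cite{BDH}. The recent preprint \cite{OAI} gives a proof of purely AC spectrum for the lattice Anderson model on $\Z^d$, $d\geq3$, with uniformly distributed potential, on an interval near the band edge. The goal of the present paper is to establish AC spectrum in the continuum. We are not aware of an earlier proof of AC spectrum for an alloy-type operator on $\R^d$ with independent and identically distributed (iid) couplings.

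\subsection{Random alloys and their spectra}

Let $u:\R^3\to[0,\infty)$ be bounded, measurable and compactly supported. We write $u_x:=u(\cdot-x)$ and assume the covering condition $\sum_{x\in\Z^3}u_x\geq c>0$. An example is the indicator function of the unit cube. Our subject is the continuum Anderson model
\begin{equation}\label{eq:H}
H_{\lambda,\omega}:=-\Delta+\lambda\sum_{x\in\Z^3}\omega_x\,u_x\qquad\text{in }{\rm L}^2(\R^3),
\end{equation}
where the $\omega_x$ are iid standard Gaussian variables and $\lambda>0$. Almost surely the potential grows at most logarithmically, so the operator is essentially self-adjoint on $C_c^\infty(\R^3)$. By ergodicity its AC spectrum is almost surely a non-random set \cite{PF}. For $\lambda=0$ this set is $[0,\infty)$.

\subsection{Statement of the main result}

\begin{theorem}\label{thm:main}
For every compact interval $I\subset(0,\infty)$ of positive length there is $\lambda_0=\lambda_0(u,I)>0$ such that for each $\lambda\in(0,\lambda_0)$, almost surely,
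\begin{equation}
I\subset\sigma_{\rm ac}(H_{\lambda,\omega}).
\end{equation}
More precisely, there is $\varphi\in{\rm L}^2(\R^3)$, with translates $\varphi_x$, such that almost surely the following holds. For Lebesgue-almost every $E\in I$ there is $x\in\Z^3$ with
\begin{equation}\label{eq:main}
0<\Im\big\langle\varphi_x,(H_{\lambda,\omega}-E-i0)^{-1}\varphi_x\big\rangle<\infty .
\end{equation}
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The theorem is the counterpart for $\R^3$ of the stability result of \cite{ASW2}. As there, we do not exclude singular spectrum within $I$. At the bottom of the spectrum, alloy-type operators are known to exhibit localization \cite{CH94,Klo95,GK13}.

\item The closest earlier work is \cite{OAI}. We use none of its results, but the following elements of our argument appear there first: the exchange of a self-consistent damping for true disorder over infinitely many scales; the division of the sites into damped and completed ones; the control of the squared resolvent entries, of their fourth moments and of the Dirichlet form given by the Ward identity; the use of unitarity to bound the effect of a defect; and the final removal of the damping by a spectral cut and a Wegner estimate. Fourth moments govern concentration already in \cite{BDH}. The flow of Section~\ref{sec:fluct} is an operator-valued form of the method of random characteristics \cite{vSW}; see also \cite{ER25}. The counting of defects follows the pattern of multiscale analysis \cite{FS83}.

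\item The lattice argument relies on the damping at a site being a positive number comparable to the variance not yet revealed. In the continuum each site has infinitely many degrees of freedom, and the damping is a compact operator. There are waves which it hardly sees, and current conservation no longer bounds the Green function. The main new steps deal with this obstacle. They are the propagation of the operator inequality \eqref{eq:bright} and the treatment of defects in Lemma~\ref{lem:heal}. Lemma~\ref{lem:cheeger} allows us to work with a diffusion bound which is local and insensitive to small errors.
\end{enumerate}
\end{remarks}

\section{An outline of the argument}

\subsection{A scattering perspective}

Write the coupling $\lambda\omega_x$ as the sum of a part $v_x$ which has been revealed and an independent Gaussian remainder of variance $\eta$. To second order, the remainder acts on a wave as a self-energy equal to $\eta$ times the local Green function. Its imaginary part absorbs current, as would a bundle of wires attached at $x$. At the start $\eta=\lambda^2$ and $v=0$, and the operator is periodic. As disorder is revealed the wires are withdrawn, and the current which they used to absorb is scattered instead.

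During this process the local Green function is a martingale. Its fluctuations are caused by waves which return to their source. In three dimensions diffusing waves rarely return, so the fluctuations are summable as $\eta\downarrow0$. The imaginary part of the Green function then survives, which means that the medium conducts current to infinity.

\subsection{An operator-valued Weyl-Titchmarsh function}

We fix $E\in I$. Let $\hh:={\rm L}^2(\supp u)$ and $J_x\psi:=u^{1/2}\psi(\cdot+x)\in\hh$, so that $J_x^*J_x=u_x$. The role of the Weyl-Titchmarsh function of \cite{ASW2} is played by the compression of the resolvent to one site. Its free value is
\begin{equation}
m^0:=J_0(-\Delta-E-i0)^{-1}J_0^*,\qquad
m^0(r,r')=u(r)^{1/2}\,\frac{e^{i\sqrt E|r-r'|}}{4\pi|r-r'|}\,u(r')^{1/2}.
\end{equation}
This is a Hilbert-Schmidt operator, and $\rho^0:=\Im m^0\geq0$ is a non-zero trace class operator.

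We shall work on tori $(\R/N\Z)^3$ with site set $\T=(\Z/N\Z)^3$. Distances $|x-y|$ refer to the maximum norm, a box is a product of intervals in $\T$, and $\chi_x$ is the indicator function of the unit cube at $x$. We write $\|\cdot\|_p$ for Schatten and $\ell^p$ norms, and $A^T:=\overline{A}{}^{\,*}$ for the transpose.

\begin{definition}
A \emph{configuration} consists of a set $X\subset\T$ of \emph{active} sites and of couplings $v\in\R^\T$. The other sites are \emph{closed}. A \emph{state} at scale $\eta$ consists of a configuration, a number $\kappa\in[\eta^{6/5},\eta]$, and Hilbert-Schmidt operators $\mu_x=\mu_x^T$ on $\hh$, $x\in X$, with $\Im\mu_x\geq0$, such that
\begin{equation}
G:=\Big(-\Delta+\sum_{x\in\T}v_xu_x-E-J^*\Sigma J\Big)^{-1},\qquad\Sigma:=\eta\mu+i\kappa,
\end{equation}
exists. Here $J:=(J_x)_{x\in X}$ maps into $\hh^X$, and $\mu$ is viewed as a block-diagonal operator. We set
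\begin{equation}
M:=JGJ^*,\quad m_x:=M_{xx},\quad\rho_x:=\Im m_x,\quad h_{xy}:=\|M_{xy}\|_2^2,\quad\vartheta:=\kappa/\eta .
\end{equation}
The state is \emph{self-consistent} if $\mu=m$.
\end{definition}

For block-diagonal operators $A=(A_x)_{x\in X}$ we define
\begin{equation}
\Theta(A)_x:=(M^*AM)_{xx},\qquad\Phi:=\eta\,\Theta,\qquad\Xi(A)_x:=(MAM)_{xx}.
\end{equation}
Norms of such maps refer to the Hilbert space $\cK$ of block-diagonal Hilbert-Schmidt operators. We write $1_y$ for the projection onto the block at $y$, and $h_x$ for the row $(h_{xy})_{y\in X}$. The following properties are used throughout.

\begin{itemize}
\item[1.] (\emph{Time reversal}) One has $M^T=M$. Transposition is unitary on $\cK$, fixes $\rho$, and intertwines $\Theta$ with its adjoint $\Theta^*(A)_x=(MAM^*)_{xx}$. Each bound on $\Theta$ below therefore also holds for $\Theta^*$.

\item[2.] (\emph{Current conservation}) The identity $\Im G=G^*J^*(\Im\Sigma)JG$ gives
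\begin{equation}\label{eq:ward}
\Im M=M^*(\Im\Sigma)M,\qquad\|JG\|^2=\|GJ^*\|^2\leq\|G\|/\kappa .
\end{equation}
In a self-consistent state this implies
\begin{equation}\label{eq:cons}
\Phi(\rho+\vartheta)=\rho .
\end{equation}

\item[3.] (\emph{Schur tests}) The trace norms of $\Theta(A)_x$ and $\Xi(A)_x$ are at most $\sum_yh_{xy}\|A_y\|$, so the scalar Schur test applies. Moreover, if $a=a^T$ is block-diagonal, positive and invertible, then by Lemma~\ref{lem:schur}
\begin{equation}\label{eq:schur}
\Theta(a)\leq\gamma\,a\quad\Longrightarrow\quad\|\Theta\|\leq\gamma\ \text{ and }\ \|\Xi\|\leq\gamma .
\end{equation}
In particular $\Phi$ is a contraction in a self-consistent state.

\item[4.] (\emph{Change of the active potential}) If $W$ is block-diagonal, $G_W:=(G^{-1}+J^*WJ)^{-1}$ and $M_W:=JG_WJ^*$, then
\begin{equation}\label{eq:res}
JG_W=(1-M_WW)JG=(1+MW)^{-1}JG,\qquad G_W=G-GJ^*(W-WM_WW)JG .
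\end{equation}
\end{itemize}

\subsection{The core of the argument}

We first fix the parameters. Let $j_0$ be a large integer and $\alpha:=2^{1/j_0}-1$. To a scale $\eta\leq\lambda^2$ we attach
\begin{equation}
\cL:=\log\frac1\eta,\quad K:=\eta^{-\alpha},\quad\Lambda:=K^{1/1000},\quad
\ell:=\frac{1}{\Lambda\lambda\sqrt\eta},\quad L:=\frac{\Lambda}{\lambda\sqrt\eta}.
\end{equation}
The lengths $\ell$ and $L$ enclose the diffusion length. The next scale is $\eta':=\eta/K$, and primed quantities refer to it. Thus $\Lambda'=\Lambda K^{\alpha/1000}$. We put $Z:=10^4/\alpha$ and always assume $\eta^{-3}\leq N\leq\eta^{-Z/10}$.

All statements are meant for $\lambda$ small enough. The constants $c,C$ and those implicit in $\lesssim$ may depend on $u$, $I$, $\alpha$ and the parameter $b$ below, but not on $E,\lambda,\eta,N$. We write $f\prec g$ if $f\lesssim K^Cg$ with a numerical exponent $C$, independent of $\alpha$. Finitely many such exponents occur, and $j_0$ is taken so large that $C\alpha\leq1/2000$ for all of them. A quantity is \emph{negligible} if it is $O(\eta^j)$ for every $j$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

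Let $\Pi$ be the orthogonal projection in $\cK$ onto the operators $g\rho=(g_x\rho_x)_x$ with $g\in\C^X$. Let $\Pi^\perp:=1-\Pi$ and
\[
\cD_R(g):=R^{-3}\sum_{x,y\in X,\ |x-y|\leq R}|g_x-g_y|^2 .
\]

\begin{definition}\label{def:good}
Let $b\geq1$. A self-consistent state is \emph{$b$-good} if it has the following four properties.
\begin{itemize}
\item[(A)] One has $|v_x|\leq\cL$ on $\T$ and $\|m_x-m^0\|_2\leq\lambda^{1/10}-\eta^{1/10}/b$ on $X$. The set $X$ fills at least the fraction $\frac12+\frac1{b\Lambda}$ of every box whose sides are at least $\ell/10$.
\item[(B)] For all $x\in X$,
\begin{gather}
\|M\|\leq\frac{b\Lambda^2}{\eta},\qquad\tr\rho_x\leq b\Lambda,\qquad\|h_x\|_1\leq\frac{b\Lambda^3}{\eta},\qquad\|h_x\|_2\leq\frac{b\Lambda^{12}}{\eta^{1/4}},\notag\\
\Phi(1)\leq b\Lambda\,\rho+b\,\eta^{1/20}.\label{eq:bright}
\end{gather}
\item[(C)] One has $\|G\|\leq b\eta^{-Z}$, and $\|\chi_xG\chi_y\|_2\leq\eta^Z$ for all $x,y\in\T$ with $|x-y|\geq bL$.
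\item[(D)] The norms $\|\eta\Xi\|$ and $\|\Pi^\perp\Phi\|$ are at most $bK^{-1/10}$, and for all $g\in\C^X$
\[
\cD_\ell(g)\leq b\,\langle g\rho,(1-\Phi)g\rho\rangle+bK^{-1/10}\|g\|_2^2 .
\]
\end{itemize}
It is \emph{$b$-admissible} if it satisfies (A), (B), (C) and, instead of (D):
\begin{itemize}
\item[(D$'$)] One has $\|\eta\Xi\|\leq bK^{-1/10}$. For $\Lambda^5\ell\leq R\leq K\ell$ and $A\in\cK$ with $\Pi A=g\rho$,
\[
\|\Pi^\perp A\|_2^2+(\ell/R)^2\,\cD_R(g)\leq b\,\Re\langle A,(1-\Phi)A\rangle+bK^{-3/2}\|A\|_2^2 .
\]
\end{itemize}
We omit $b$ when it is some constant.
\end{definition}

By (A), $c\leq\|\rho_x\|_2\leq C$. Inequality \eqref{eq:bright} says that a source which emits little current produces only a small wave. It substitutes for a lower bound on $\rho$. The bound on $\|h_x\|_2$ reflects the decay $h_{xy}\sim|x-y|^{-1}$ of a diffusing intensity in three dimensions.

The proof has three parts.
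\begin{itemize}
\item[1.] At $\eta=\lambda^2$ there is an admissible state (Appendix~\ref{app:init}).
\item[2.] Good states are admissible (Section~\ref{sec:diff}). Revealing the disorder from $\eta$ down to $\eta'$ turns an admissible state into a good one w.o.p.\ (Section~\ref{sec:fluct}).
\item[3.] In infinite volume this step fails somewhere at every scale. We close all sites near such a defect and show that it is invisible at a much smaller scale (Section~\ref{sec:stab}).
\end{itemize}

\section{Good states and their stability}

In this section $\|\Sigma\|\leq1$ and $|v_x|\leq\cL$. Since $(1-\Delta)^{-1}$ has finite Schatten norms for $p>3/2$, the norms $\|G\|_{7/4}$ and $\|G\|_2$ are at most $N^3(1+\|G\|)$. By interpolation, a product of $G$ with polynomially bounded factors has negligible Hilbert-Schmidt norm whenever it has negligible norm.

\begin{lemma}\label{lem:decay}
Under \emph{(C)} one has $\|\chi_xG\chi_y\|_2\leq\eta^{c|x-y|/L}$ for $|x-y|\geq bL$. In particular, $G$ is negligible beyond the distance $\cL L$.
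\end{lemma}

\begin{proof}
Let $\gamma(R)$ be the maximum of the left side over $|x-y|\geq R$. If a smooth cutoff $\zeta$ is one near $y$ and zero near $x$, then $\chi_xG\chi_y=\chi_xG[\zeta,G^{-1}]G\chi_y$. Let $\zeta$ vary halfway between $x$ and $y$, and bound the gradient in the commutator by the Caccioppoli inequality. This gives $\gamma(2R+C)\leq N^4\gamma(R)^2$. Since $N^4\gamma(bL)\leq\eta^{Z/2}$, iteration proves the claim.
\end{proof}

We call $\widetilde M$ \emph{close} to $M$ if $D:=\widetilde M-M$ satisfies, for all $x,y\in X$,
\begin{equation}\label{eq:close}
\|D_{xy}\|_2\leq\eta^{1/6},\qquad\eta\sum_z\|D_{xz}\|_2^2\leq\eta^{1/6},\qquad|\tr\Im D_{xx}|\leq1,\qquad\eta\|D\|\lesssim\Lambda^2 .
\end{equation}

\begin{lemma}\label{lem:pert}\leavevmode
\begin{enumerate}
\item If $M$ satisfies the bounds in \emph{(A), (B)} and in \emph{(D)} or \emph{(D$'$)}, then so does every $\widetilde M=\widetilde M^T$ close to it, with a larger $b$.
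\item Assume \emph{(C)}, $\Im\Sigma\geq\kappa/2$ and $\|M\|+\max_x\|h_x\|_1\prec\eta^{-1}$. Let $W=W^T$ be block-diagonal with $w:=\|W\|/\eta\prec\eta^{2/11}$. Then $M_W$ is close to $M$, and
\[
\|(M_W-M)_{xy}\|_1\prec w,\qquad\|G_W\|\lesssim(1+w/\vartheta)\|G\| .
\]
The decay bound in \emph{(C)} holds for $G_W$ with a larger $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the Cauchy-Schwarz inequality and the scalar Schur test, $\Phi$, $\eta\Xi$ and $\Phi(1)$ change by at most $\eta^{1/13}$ in norm. The operator $\rho$ and the projection $\Pi$ change by $O(\eta^{1/6})$. Finally $\sum_y\|D_{xy}\|_2^4\leq\eta^{-1/2}$.

(ii) We have $\|MW\|\prec w$, so $G_W$ exists, and $M_W-M=-MWM_W$. This gives the bound on the entries, as well as $\eta\sum_y\|(M_W-M)_{xy}\|_2^2\prec w^2$ and $\eta\|M_W-M\|\prec w$. Moreover $G_W=G-GJ^*W\sum_{j\geq0}(-MW)^jJG$, so the norm bound follows from \eqref{eq:ward}. The terms with $j>40Z$ add up to at most $\eta^{2Z}$ in Hilbert-Schmidt norm. By Lemma~\ref{lem:decay} the other terms are equally small beyond a distance $CL$.
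\end{proof}

\begin{lemma}[Restoring self-consistency]\label{lem:reset}
Let a state satisfy \emph{(A), (B), (C)} and either \emph{(D)} or \emph{(D$'$)}. Assume $e:=\max_x\|m_x-\mu_x\|_2\leq\eta^{2/11}$ and $(e/\eta)\|G\|\lesssim\eta^{-Z}$. Then a change of the $\mu_x$ of size $\prec e$ produces a good, respectively admissible, state.
\end{lemma}

\begin{proof}
Let $|D|:=\max_x\|D_x\|_2$. Denote by $\mu+F(D)$ the value of $m$ when $\mu$ is replaced by $\mu+D$. By \eqref{eq:res} and (B),
\[
F(D)=m-\mu+\eta\Xi(D)+Q(D),
\]
where $Q(0)=0$ and $Q$ has Lipschitz constant $O(\Lambda^5\delta)$ on the ball $|D|\leq\delta\leq\eta^{1/6}$.

By \eqref{eq:ward}, $\Phi(\rho)\leq\rho+\eta^{1/6}$. With \eqref{eq:bright}, induction gives $\Phi^j(1)\leq2b\Lambda\rho+b\eta^{1/20}$ for $1\leq j\leq\cL^2$. The Cauchy-Schwarz inequality, applied to the sum over paths, then shows $\|(\eta\Xi)^jD\|\lesssim\Lambda|D|$. One further factor $\eta\Xi$ converts the operator norm into $|\cdot|$ at the cost $b\Lambda^3$. For $j>\cL^2$ we use $|(\eta\Xi)^jD|\leq N^{3/2}2^{-j}|D|$. Hence the norm $|D|_*:=\sum_{j\geq0}|(\eta\Xi)^jD|$ lies between $|D|$ and $\Lambda^5|D|$, and $\eta\Xi$ contracts it by the factor $1-\Lambda^{-5}$.

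It follows that $F$ is a contraction of the ball $|D|_*\leq2\Lambda^{10}e$. Its iterates starting from $0$ preserve the symmetry of $\mu+D$ and the sign of its imaginary part. The fixed point therefore defines a self-consistent state, and Lemma~\ref{lem:pert} applies to it.
\end{proof}

The next lemma shows that goodness is a local property. Its first step is a local form of the uniqueness argument of \cite{HRS}.

\begin{lemma}[Gluing]\label{lem:glue}
Let $R:=\eta^{-2}$ and $\kappa=\eta^{6/5}$. Suppose that on the cube of radius $R$ around each $x\in\T$ a configuration agrees, up to translation, with the configuration of a $b$-good state on some torus. Then it is itself the configuration of a good state.
\end{lemma}

\begin{proof}
A superscript $x$ will refer to the model at $x$. Let $x'\in X$ with $|x-x'|\leq R/2$, and let $D_z:=m^x_z-m^{x'}_z$. For $|z-x'|\leq R/5$, the resolvent identity with a smooth cutoff and Lemma~\ref{lem:decay} give, up to a negligible error,
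\[
D_z=\eta\sum_{|y-z|\leq\cL L}M^x_{zy}\,D_y\,M^{x'}_{yz}.
\]
Put $d_z:=\|(\rho_z^x+\vartheta)^{-1/2}D_z(\rho_z^{x'}+\vartheta)^{-1/2}\|$. By \eqref{eq:cons}, $\Phi(\rho+\vartheta)\leq(1-c\vartheta)(\rho+\vartheta)$ in both models. The Cauchy-Schwarz inequality yields $d_z\leq(1-c\vartheta)\max_{|y-z|\leq\cL L}d_y$, again up to a negligible error. This can be iterated $\eta^{-1/2}$ times, while $\vartheta=\eta^{1/5}$. So $D_z$ is negligible near $x'$, first in norm and then, by the displayed identity, in Hilbert-Schmidt norm.

Now set $\mu_x:=m^x_x$. Within distance $R/3$ of $x$ the resulting operator differs negligibly from that of the model at $x$. With smooth cutoffs $\zeta_x$ to these regions, $\sum_x\zeta_xG^x\chi_x$ is a right inverse up to a negligible error. The operator has index zero, so $G$ exists. In the same way $G\chi_y-\zeta_xG^x\chi_y$ is negligible for $|y-x|\leq R/5$. Thus $m-\mu$ is negligible, and the bounds which concern a single row carry over. For $\tr\rho_x$ one uses \eqref{eq:ward}. The density condition carries over by subdividing boxes.

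The operators $G$, $M$, $\Xi$ and $\Pi^\perp\Phi$ have range $\cL L$ up to negligible errors. Their norms are therefore bounded by a constant times the largest norm of their compressions to cubes of side $R/10$. Finally, apply the inequality in (D) to $\zeta_jg$, where $\sum_j\zeta_j^2=1$ is a smooth partition of unity on the scale $R/10$. Both quadratic forms have kernels with bounded absolute row sums, so summing over $j$ costs $O((\cL L/R)^2)\|g\|_2^2$. Lemma~\ref{lem:reset} completes the proof.
\end{proof}

\section{Diffusion bounds}\label{sec:diff}

\subsection{An isoperimetric improvement}

Passing from $\eta$ to $\eta'$ multiplies additive errors by $K$, so the error term in (D) is too large to be iterated. The positivity of $\Phi$ allows us to remove it.

\begin{lemma}\label{lem:cheeger}
A good state with $\vartheta\leq K^{-2}$ is admissible.
\end{lemma}

\begin{proof}
The numbers $p_{xy}:=\eta\|\rho_y^{1/2}M_{yx}\rho_x^{1/2}\|_2^2$ are symmetric and non-negative. By \eqref{eq:cons} and (B), each block of $\Phi(\rho)-\rho$ is $O(K^{-3/2})$ in trace norm. Hence $\sum_yp_{xy}=\|\rho_x\|_2^2+O(K^{-3/2})$. Discarding the negligible terms with $|x-y|>\cL L$, we get
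\begin{equation}\label{eq:dirichlet}
\langle g\rho,(1-\Phi)g\rho\rangle=\cE(g)+O(K^{-3/2})\|g\|_2^2,\qquad\cE(g):=\tfrac12\sum_{x,y}p_{xy}|g_x-g_y|^2 .
\end{equation}

Let $L_1:=\Lambda^3L=\Lambda^5\ell$. Fix $x_0\in\T$ and put $\pi_x:=e^{-|x-x_0|_1/L_1}$, with the $\ell^1$ distance. Let $S\subset X$ satisfy $\pi(S)\leq\pi(X)/2$. We claim that
\begin{equation}\label{eq:iso}
\frac{\ell}{L_1}\,\pi(S)\lesssim\ell^{-3}\sum_{x\in S,\ y\in X\setminus S,\ |x-y|\leq\ell}\pi_x\ \leq\ \cD_\ell(\sqrt\pi\,1_S).
\end{equation}
To see this, divide $\T$ into a grid of boxes $Q$ with sides in $[\ell/4,\ell/2]$, and let $s_Q$ be the mean of $1_S$ over $X\cap Q$. By the density condition, a constant times the middle term bounds both $\sum_Q\sum_{x\in X\cap Q}\pi_x|1_S(x)-s_Q|$ and the sum of $\pi(Q)|s_Q-s_{Q'}|$ over adjacent boxes. The exponential weight satisfies an $\ell^1$ Poincar\'e inequality on the grid with constant $O(L_1/\ell)$. In one dimension this follows by telescoping from $x_0$, and it passes to products. Since $\inf_c\sum_{x\in X}\pi_x|1_S(x)-c|=\pi(S)$, we obtain \eqref{eq:iso}.

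On the other hand, (D) and \eqref{eq:dirichlet} give
\[
\cD_\ell(\sqrt\pi\,1_S)\lesssim\sum_{x\in S,\ y\notin S}\pi_xp_{xy}+\big((\cL L/L_1)^2+K^{-1/10}\big)\pi(S).
\]
The last bracket equals $\cL^2\Lambda^{-6}+\Lambda^{-100}$, which is much smaller than $\ell/L_1=\Lambda^{-5}$. So the weighted graph has Cheeger constant at least $c\ell/L_1$, and Cheeger's inequality yields
\[
\inf_c\sum_{x\in X}\pi_x|g_x-c|^2\lesssim(L_1/\ell)^2\sum_{x,y}\pi_xp_{xy}|g_x-g_y|^2 .
\]
Summing over $x_0$ gives $(\ell/L_1)^2\cD_{L_1}(g)\lesssim\cE(g)$. Comparing averages along chains of adjacent boxes with sides in $[L_1/4,L_1/2]$ gives $\cD_R\lesssim(R/L_1)^2\cD_{L_1}$. Therefore
\begin{equation}\label{eq:poincare}
(\ell/R)^2\,\cD_R(g)\lesssim\cE(g)\qquad\text{for }L_1\leq R\leq K\ell .
\end{equation}

It remains to bound the cross terms between $g\rho$ and $\Pi^\perp A$. Let $Q$ be a box of the last grid, $Q^+$ its $\cL L$-neighborhood, and $g_Q$ the mean of $g$ over $X\cap Q^+$. On $Q$ we have, up to a negligible error,
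\[
\Pi^\perp\Phi(g\rho)=\Pi^\perp\Phi\big((g-g_Q)1_{Q^+}\rho\big)+g_Q\,\Pi^\perp(\Phi(\rho)-\rho).
\]
Thus $\|\Pi^\perp\Phi(g\rho)\|_2^2\lesssim K^{-1/5}\cD_{L_1}(g)+K^{-3}\|g\|_2^2\lesssim K^{-1/10}\cE(g)+K^{-3}\|g\|_2^2$, and likewise for $\Phi^*$. Consequently
\[
\Re\langle A,(1-\Phi)A\rangle\geq\tfrac12\cE(g)+\tfrac12\|\Pi^\perp A\|_2^2-CK^{-3/2}\|A\|_2^2 .
\]
Together with \eqref{eq:poincare} this is (D$'$).
\end{proof}

\subsection{The multiple scattering series}

Suppose that the fraction $\tau_x$ of the remaining variance is revealed at $x$. The intensity will turn out to follow the series
\begin{equation}\label{eq:hat}
\widehat\Theta:=\sum_{j\geq0}(\Phi\tau)^j\,\Theta,\qquad\widehat h_{xy}:=\tr\widehat\Theta(1_y)_x=\widehat h_{yx}.
\end{equation}

\begin{proposition}\label{prop:series}
Consider an admissible state and a set $B\subset X$ with $|B|\leq K^{1/10}\eta^{-3/2}$. Let $\tau=1$ on $B$ and $\tau=1-1/K$ on $X\setminus B$. Then \eqref{eq:hat} converges, and $\widehat\Phi:=\eta'\widehat\Theta$ has the following properties.
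\begin{enumerate}
\item $\widehat\Phi(1)\lesssim\Lambda\rho+K^{-1}\Phi(1)$.
\item $\|\widehat h_x\|_2\lesssim\Lambda^{10}(\eta')^{-1/4}$.
\item $\widehat h_{xy}$ is negligible for $|x-y|>R_0:=\cL^6K^{1/2}L$.
\item $\|\Pi^\perp\widehat\Phi\|\leq K^{-1/4}$, and $\cD_{\ell'}(g)\leq C_0\Re\langle g\rho,(1-\widehat\Phi)g\rho\rangle+K^{-1/4}\|g\|_2^2$ with $C_0$ independent of $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first treat $B=\emptyset$, and mark this case by a bar. Thus $\overline\Phi=K^{-1}\sum_{j\geq0}(1-1/K)^j\Phi^{j+1}$.

(i) From $\Phi(\rho)\leq\rho$ and \eqref{eq:bright} we get $\Phi^j(1)\leq2b\Lambda\rho+2^{1-j}\Phi(1)$ for $j\geq1$. Both $\overline\Phi$ and $\overline\Phi{}^2$ are convex combinations of these powers with weights at most $1/K$. So both $\overline\Phi(1)$ and $\overline\Phi{}^2(1)$ obey (i). Taking traces gives $\eta'\|\overline h_x\|_1\lesssim\Lambda^2$.

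(ii) We use Nash's argument \cite{Nash}. Let $A_s:=e^{-s(1-\Phi)}\Theta(1_x)$. Since $\|\Phi^{*j}(1)\|\lesssim\Lambda$, we have $\|A_s\|_1\lesssim\Lambda^4/\eta$. The density condition gives $\|g\|_2^2\lesssim\cD_R(g)+R^{-3}\|g\|_1^2$. For $\Lambda^5\ell\leq R\leq K^{1/2}\ell$, condition (D$'$) therefore implies
\[
\frac{d}{ds}\|A_s\|_2^2\leq-c\,(\ell/R)^2\big(\|A_s\|_2^2-CR^{-3}\Lambda^8\eta^{-2}\big).
\]
Given $s\in[\Lambda^{12},K]$, integrate over $[0,s]$ with $R=\ell\sqrt s/\Lambda$. This shows $\|A_s\|_2\lesssim\Lambda^7\eta^{-1/4}s^{-3/4}$. For the other values of $s$ we use that $\|A_s\|_2$ decreases from $\|A_0\|_2\leq\|h_x\|_2$. Hence
\begin{equation}\label{eq:nash}
\|\overline\Theta(1_x)\|_2=\Big\|\frac K{K-1}\int_0^\infty e^{-s/(K-1)}A_s\,ds\Big\|_2\lesssim\Lambda^7K^{1/4}\eta^{-1/4}.
\end{equation}
Taking traces in $\overline\Theta=\Theta+(1-1/K)\Phi\overline\Theta$ costs a factor $b\Lambda^3$, which gives (ii).

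(iii) We use Davies' method \cite{Davies}. Divide $\T$ into boxes with sides in $[\cL L,2\cL L]$, and discard the negligible blocks of $\Phi$ between non-adjacent boxes. Let $\phi$ be a real function with Lipschitz constant $(\cL^2K^{1/2}L)^{-1}$, and let $\delta:=\cL^{-1}K^{-1/2}$. Subtracting a constant from $\phi$ on each pair of boxes shows that $\|[\phi,\Phi]\|\lesssim\delta$ and $e^\phi\Phi e^{-\phi}=\Phi+[\phi,\Phi]+O(\delta^2)$. By time reversal $\Pi\Phi\Pi$ is self-adjoint, so
\[
|\Re\langle A,[\phi,\Phi]A\rangle|\lesssim\delta\,\|A\|_2\,\|\Pi^\perp A\|_2 .
\]
By (D$'$), the real part of $1-(1-1/K)e^\phi\Phi e^{-\phi}$ is then at least $1/(2K)$. Hence $\overline\Phi$ and $\overline h$ are negligible beyond the distance $\cL^4K^{1/2}L$.

(iv) For $A\in\cK$ let $F:=(1+(K-1)(1-\Phi))^{-1}A$. Then $\|F\|_2\leq\|A\|_2$ and $\overline\Phi A=\Phi F=F-(A-F)/(K-1)$. Moreover,
\[
\Re\langle A,(1-\overline\Phi)A\rangle=K\Re\langle F,(1-\Phi)F\rangle+\tfrac K{K-1}\|A-F\|_2^2 .
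\]
Apply (D$'$) to $F$ with $R=\ell'$. This gives $\|\Pi^\perp\overline\Phi\|\lesssim K^{-1/2}$. Since $K(\ell/\ell')^2=K^{\alpha/500}\geq b$, it also gives the inequality in (iv), with $C_0$ independent of $b$ and with error $O(K^{-1/2})\|g\|_2^2$.

For general $B$, rearranging the positive terms of \eqref{eq:hat} gives $\widehat\Phi=\sum_{k\geq0}(\overline\Phi1_B)^k\overline\Phi$. By (ii) and the Cauchy-Schwarz inequality,
\[
\eta'\sum_{y\in B}\overline h_{xy}\lesssim K^{-7/10}\Lambda^{10},
\]
so this sum is at most $K^{-2/3}$. The Schur test yields $\|\overline\Phi1_B\|\leq K^{-3/10}$. Hence $\|\widehat\Phi-\overline\Phi\|\leq2K^{-3/10}$, which proves (iv). The terms with $k>\cL$ are negligible, which proves (iii). Claim (ii) follows from $\widehat\Theta=\overline\Theta+\overline\Phi1_B\widehat\Theta$ and \eqref{eq:nash}. In (i), the term $k=1$ is at most $\overline\Phi{}^2(1)$, and a term $k\geq2$ is at most $C\Lambda K^{-2(k-1)/3}\,\overline\Phi(1)$.
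\end{proof}

\section{Fluctuation bounds}\label{sec:fluct}

\subsection{Revealing the disorder}

Consider a self-consistent state which satisfies (A) and (B), and numbers $\tau_x\in(0,1]$. For $t\in[0,\eta]$ let $T_t$ be the diagonal operator with entries $\min(t,\eta\tau_x)$, and let $\dot T$ be its derivative. Take independent standard Brownian motions $\beta_x$. We define $G_t:=G_{W(t)}$ by
\begin{equation}
W_x(t)=\beta_x\big(\min(t,\eta\tau_x)\big)+\int_0^t\dot T_x\,m_x(s)\,ds,\qquad m_x(s):=J_xG_sJ_x^* .
\end{equation}
The first term reveals disorder. The second one withdraws absorption, since it replaces $\Sigma$ by $\Sigma_t:=\eta m+i\kappa-\int_0^t\dot T\,m(s)\,ds$. Symbols which carry a time refer to $G_t$. As long as $\|m(s)-m\|\leq\eta^{1/5}/2$, we have
\begin{equation}\label{eq:ImSigma}
\Im\Sigma_t\geq(\eta-t)\rho+\kappa/2 .
\end{equation}
A vector in the kernel of $G^{-1}+J^*W(t)J$ is then annihilated by $J$, and hence vanishes. So $G_t$ exists, $\|M_t\|\leq2/\kappa$, and the equation has a unique pathwise solution.

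A \emph{wave} is an operator $\Psi_t=JG_t\Omega$, where the source $\Omega$ is a fixed bounded operator into ${\rm L}^2$. We denote its blocks by $\Psi_{t,x}$. The columns $M_t1_x$ are examples. The drift of $W$ cancels the It\^o correction, so waves are local martingales:
\begin{equation}\label{eq:sde}
d\Psi_t=-\sum_z\dot T_z\,M_t1_z\Psi_t\,d\beta_z .
\end{equation}
For block-diagonal $f$ we abbreviate $f_t:=f-T_t\Theta(f)$.

\begin{theorem}\label{thm:flow}
Suppose that \eqref{eq:hat} converges and that, for some $\Gamma\in[1,K^3]$ and all $x$,
\begin{equation}\label{eq:flowhyp}
\eta\widehat\Theta(1)\leq\Gamma\rho+\eta^{1/30},\qquad\|\widehat h_x\|_1\leq K^3\eta^{-1},\qquad\|\widehat h_x\|_2\leq K^3\eta^{-1/4}.
\end{equation}
Then w.o.p.\ the flow exists on $[0,\eta]$, and the following bounds hold for all $t$ and $x$.
\begin{enumerate}
\item $\|m_x(t)-m_x\|_2+|\tr(m_x(t)-m_x)|\prec\eta^{1/4}$.
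\item For any given $S\subset X$ one has $\Theta_t(1_S)_x\leq\widehat\Theta(1_S)_x+\eta^{-9/10}$, and the same inequality holds between the traces.
\item $\|\Theta_\eta-\widehat\Theta\|+\|\Xi_\eta(1-T_\eta\Xi)-\Xi\|\leq\eta^{-9/10}$.
\item $\|h_x(t)\|_2\lesssim\cL^3\|\widehat h_x\|_2+\eta^{-1/7}$ and $\|M_t\|\leq2\|M\|+\cL^8\Gamma/\eta$.
\item Let a wave with source space $\C^r$ satisfy $r\leq\eta^{-1/1000}$, $\eta\|\Psi\|^2\leq1$ and $\max_x\|\Psi_x\|^2\leq\eta^{1/5}$. For any given $f$ with $\|f\|\prec1$,
\[
\|\Psi_{t,x}-\Psi_x\|^2\leq\eta^{1/3},\qquad\eta\|\Psi_t\|^2\prec1,\qquad\eta\,\|\Psi_t^*f_t\Psi_t-\Psi^*f\Psi\|\leq\eta^{1/25}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\mathfrak m:=2\|M\|+\cL^8\Gamma/\eta$. We stop the flow at the first time when one of the bounds
\begin{equation}\label{eq:stop}
\begin{gathered}
\|m_x(t)-m_x\|_2\leq\tfrac12\eta^{1/5},\qquad\|M_t\|\leq\mathfrak m,\qquad\eta\Theta_t(1)\leq\Gamma\rho+K^{-1},\\
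\|h_x(t)\|_1\leq K^4\eta^{-1},\qquad\|h_x(t)\|_2\leq K^4\eta^{-1/4}
\end{gathered}
\end{equation}
is saturated. We shall prove (i)--(iv) for the stopped flow, with a strict inequality for $\|M_t\|$. They improve on \eqref{eq:stop}, so that w.o.p.\ the flow is not stopped. All martingales are estimated by Lemma~\ref{lem:mart}.

\emph{Step 1: two deterministic bounds.} Let $\tilde\rho:=\rho+K^{-3}$. Current conservation and \eqref{eq:ImSigma} give $(\eta-t)\Theta_t(\rho)\leq\Im m(t)\leq\tilde\rho$. By \eqref{eq:stop}, $K^{-3}\Theta_t(1)\leq\tilde\rho/\eta$. Hence
\begin{equation}\label{eq:a}
\Theta_t(\tilde\rho)\leq a(t)\,\tilde\rho,\qquad a(t):=\min\Big(\frac2{\eta-t},\frac{CK^3}\eta\Big),\qquad\exp\int_0^\eta a(t)\,dt\lesssim K^6 .
\end{equation}
So $\Theta_t$ has norm at most $a(t)$ with respect to $\|\tilde\rho^{-1/2}\cdot\tilde\rho^{-1/2}\|$. By \eqref{eq:schur}, $\Theta_t$ and $\Xi_t$ have norm at most $a(t)$ on $\cK$.

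Next let $M^\sharp$ stand for $M_t$ or $M_t^*$, and let $\Psi$ be any Hilbert-Schmidt operator into $\hh^X$. The numbers $\|(M^\sharp f\Psi)_z\|_2^2$ have sum $\prec\eta^{-2}\|f\Psi\|_2^2$ and maximum $\prec\eta^{-1}\|f\Psi\|_2^2$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:basic}
\sum_z\|\Psi_z\|_2^2\,\|(M^\sharp f\Psi)_z\|_2^2\prec\eta^{-3/2}\Big(\sum_z\|\Psi_z\|_2^4\Big)^{1/2}\|f\Psi\|_2^2 .
\end{equation}
For $\Psi=M^\sharp1_x$ the right side is $\prec\eta^{-7/4}\sum_w\|f_w\|^2h_{wx}(t)$.

\emph{Step 2: proof of \emph{(i)} and \emph{(ii)}.} The martingales in (i) have quadratic variation at most $\int\|h_x(t)\|_2^2\,dt\prec\eta^{1/2}$. For (ii), let $\cR_tf:=\Theta_t(f_t)-\Theta(f)$. It\^o's formula gives
\begin{equation}\label{eq:R}
d\cR_tf=\Theta_t(\dot T\,\cR_tf)\,dt-\sum_z\dot T_z\,\cX_z(f_t)\,d\beta_z,\qquad
\cX_z(f)_x:=M_{zx}^*(M^*fM)_{zx}+(M^*fM)_{xz}M_{zx},
\end{equation}
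where $M=M_t$ in the last expression and $M_{zx}^*$ is the adjoint of the block. Let $\|f\|\prec1$. By \eqref{eq:basic}, $\sum_z\|\cX_z(f_t)_x\|_1^2\prec\eta^{-11/4}$. So each block of the martingale term, and its trace, is $\prec\eta^{-7/8}$. Gronwall's inequality with \eqref{eq:a}, followed by the bound on $\|h_x(t)\|_1$, gives
\begin{equation}\label{eq:Rsup}
\|(\cR_tf)_x\|+|\tr(\cR_tf)_x|\prec\eta^{-7/8}.
\end{equation}
Now choose $f=f^S:=1_S+T_\eta\widehat\Theta(1_S)$. Then $\Theta(f^S)=\widehat\Theta(1_S)$ and
\begin{equation}\label{eq:fS}
f^S_t=1_S+(T_\eta-T_t)\widehat\Theta(1_S)\geq1_S .
\end{equation}
This proves (ii).

\emph{Step 3: proof of \emph{(iii)}.} Let $[f]^2:=\sum_w\|f_w\|^2$. The Schur test gives $[f_t]\prec[f]$. Summing \eqref{eq:basic} over $x$, we get
\[
\sum_z\|\cX_z(f)\|_2^2\prec\eta^{-11/4}[f]^2 .
\]
For $A\in\cK$, the first term of $\cX_z$ contributes $\sum_w\tr\big(f_w(MA^*M^*)_{wz}M_{wz}^*\big)$ to $\langle A,\cX_z(f)\rangle$. The second term is similar. So \eqref{eq:basic} also gives
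\[
\sum_z\ \sup_{[f]\leq1}|\langle A,\cX_z(f)\rangle|^2\prec\eta^{-11/4}\|A\|_2^2 .
\]
These are the two variance bounds required in Lemma~\ref{lem:mart}(ii). As maps on $\cK$, the $\cX_z$ have polynomially bounded Hilbert-Schmidt norms, because they multiply by Hilbert-Schmidt operators on both sides. With Gronwall's inequality we conclude that
\begin{equation}\label{eq:Rop}
\|\cR_tF\|\prec\eta^{-7/8}
\end{equation}
if $F$ is the identity on $\cK$, or a given linear map on $\ell^2(X)$ with $[Fg]\prec\|g\|_2$. Since $\Theta_\eta-\widehat\Theta=\cR_\eta(1+T_\eta\widehat\Theta)$, this bounds the first term in (iii). The same argument with $M$ in place of $M^*$ bounds the second term.

\emph{Step 4: proof of \emph{(iv)}.} The quadratic variation of $(M_t)_{yx}$ is $Q_y(t):=\int_0^t\tr\Theta_s(\dot T\Theta_s(1_y))_x\,ds$. Write $f^{\{y\}}_t=1_y+g^y_t$ as in \eqref{eq:fS}. Applying It\^o's formula to $\Theta_t(g^y_t)$, we find
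\[
Q_y(t)+\tr\Theta_t(g_t^y)_x=\widehat h_{xy}-h_{xy}+\int_0^t\tr\Theta_s\big(\dot T\,\cR_sf^{\{y\}}\big)_x\,ds-\sum_z\int_0^t\dot T_z\tr\cX_z(g_s^y)_x\,d\beta_z .
\]
The second term on the left is non-negative. We estimate the right side in $\ell^2$ with respect to $y$. By \eqref{eq:Rop} with $Fg=\sum_yg_yf^{\{y\}}$, the time integral is $\prec\eta\cdot\eta^{-1/4}\cdot\eta^{-7/8}=\eta^{-1/8}$. Since $\|(g_s^y)_w\|\leq\eta\widehat h_{wy}$, the martingale has quadratic variation
\[
\prec\int_0^\eta\eta^{-7/4}\sum_wh_{wx}(s)\,\eta^2\|\widehat h_w\|_2^2\,ds\prec\eta^{-1/4}.
\]
Finally, w.o.p.\ $h_{xy}(t)\leq2h_{xy}+2\cL^3(Q_y(t)+\eta^Z)$. This proves the first part of (iv).

For the martingale $M_t$, the two variance operators are $M_t^*\dot T\Theta_t(1)M_t$ and its transpose. By \eqref{eq:ImSigma}, $(\eta-t)M_t^*\rho M_t\leq\Im M_t$. So their norm is at most
\[
\frac\Gamma\eta\min\Big(\frac{\mathfrak m}{\eta-t},\,C\mathfrak m^2\Big)+\frac{\mathfrak m^2}{K\eta}.
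\]
The time integral of this is $\lesssim\mathfrak m^2(\cL^{-7}+K^{-1})$. Hence $\|M_t-M\|\leq\mathfrak m/4$ w.o.p.

\emph{Step 5: proof of \emph{(v)}.} Stop also when $\|\Psi_{t,x}\|^2=4\eta^{1/5}$ or $\eta\|\Psi_t\|^2=K^4$. Until then $\sum_z\|\Psi_{t,z}\|_2^4\prec r^2\eta^{-4/5}$. So $\Psi_{t,x}$ has quadratic variation $\prec\eta\cdot\eta^{-1/4}\cdot r\eta^{-2/5}=r\eta^{7/20}$. The drift of $\Psi_t^*f_t\Psi_t$ is $\Psi_t^*\dot T(\cR_tf)\Psi_t$, and its time integral is $\prec\eta^{-7/8}$ by \eqref{eq:Rsup}. By \eqref{eq:basic} the quadratic variation is $\prec r^2\eta^{-19/10}$. This gives the first and the third bound in (v). The choice $f=f^X$ yields $\eta\|\Psi_t\|^2\lesssim K^3$. So the additional stopping does not occur.
\end{proof}

\subsection{From one scale to the next}

To a wave we attach two non-negative operators on its source space, the \emph{mass} and the \emph{current}
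\[
\sn:=\eta\,\Psi^*\Psi,\qquad\sq:=\eta\,\Psi^*\rho\,\Psi .
\]

\begin{theorem}\label{thm:step}
There is a constant $b_0$, independent of $b$, with the following property. Consider a $b$-admissible state, and let $B$ and $\tau$ be as in Proposition~\ref{prop:series}. Assume either that $\kappa=\eta^{6/5}$ and $\kappa'=(\eta')^{6/5}$, or that $B=\emptyset$ and $\kappa'=\kappa\leq\eta'$. Then w.o.p.
\[
X':=X\setminus B,\qquad v'_x:=v_x+1_X(x)\,\beta_x(\eta\tau_x)
\]
is the configuration of a $b_0$-good state with parameters $\eta',\kappa'$. It satisfies $\|G'\|\leq\eta^{-7}\|G\|$ and $\|J'G'\phi\|\leq\eta^{-2}\|JG\phi\|$ for all $\phi$.

In the first case, let $\Psi=JG\Omega$ be as in Theorem~\ref{thm:flow}(v), and assume $\|1_{X'}\Psi\|\leq\eta$. Then w.o.p.\ the wave $\Psi'=J'G'\Omega$ satisfies
\begin{equation}\label{eq:wave}
\|\sq'-\sq\|\leq\eta^{1/30},\qquad\sn'\leq C\Lambda\,\sq+\eta^{1/30},\qquad\max_x\|\Psi'_x\|^2\leq\eta^{1/4}.
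\end{equation}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:series}, the hypothesis \eqref{eq:flowhyp} holds with $\Gamma=CK\Lambda$. We first check that $G_\eta$, with $M_\eta$ restricted to $X'$, satisfies (A)--(D) at scale $\eta'$ with a constant independent of $b$. Factors which depend on $b$, and powers of $\cL$, are absorbed by $\Lambda'/\Lambda$.

Condition (A) follows from Theorem~\ref{thm:flow}(i), from the bound $|\beta_x|\leq1$, which holds w.o.p., and from $|B|/(\ell')^3\leq K^{-1}$. Condition (B) follows from Theorem~\ref{thm:flow}(i), (ii), (iv) and Proposition~\ref{prop:series}(i), (ii). In particular,
\[
\eta'\Theta_\eta(1)\lesssim\Lambda\rho+K^{-1}\eta^{1/20},\qquad\eta'\|h_x(\eta)\|_1\lesssim\Lambda^2 .
\]
Condition (D) follows from Theorem~\ref{thm:flow}(iii) and Proposition~\ref{prop:series}(iv). Here $\|T_\eta\Xi\|\leq1/2$ gives $\|\eta'\Xi_\eta\|\lesssim1/K$.

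For (C), let $p:=\lceil\cL^{1/2}\rceil$ and consider
\[
\mathcal W_t:=\sum_{x,y}w_{xy}\,\big\|\tilde\rho_x^{1/2}(M_t)_{xy}\,\tilde\rho_y^{1/2}\big\|_2^2,\qquad w_{xy}:=\Big(1+\frac{|x-y|}{pR_0}\Big)^p .
\]
By Lemma~\ref{lem:decay}, $\mathcal W_0\leq\eta^{-C}$. By Theorem~\ref{thm:flow}(ii) and Proposition~\ref{prop:series}(iii), we may add the condition $\sum_{y:|y-x|>R_0}h_{xy}(t)\leq2\eta^{-9/10}$ to \eqref{eq:stop}. The drift of $\mathcal W_t$ is
\[
\sum_{x,y,z}\dot T_z\,w_{xy}\,\big\|\tilde\rho_x^{1/2}(M_t)_{xz}(M_t)_{zy}\,\tilde\rho_y^{1/2}\big\|_2^2 .
\]
Distinguishing which of the two jumps is shorter, we have
\[
w_{xy}\leq w_{zy}\big(3+2^p1_{|x-z|>R_0}\big)+w_{xz}\big(3+2^p1_{|z-y|>R_0}\big).
\]
In the first term we sum over $x$, and in the second over $y$. By \eqref{eq:a} and the added condition, the drift is at most $8a(t)\mathcal W_t$. So the stopped process has expectation $\prec\mathcal W_0$, and w.o.p.\ $\mathcal W_\eta\leq\exp(\cL^{5/4})$. Since $w_{xy}\geq\exp(c\cL^{3/2})$ for $|x-y|\geq L'/4$, the operator $M_\eta$ is negligible beyond that distance. By \eqref{eq:res} and \eqref{eq:ward}, $G_\eta$ is negligible beyond $L'$, and $\|G_\eta\|\leq\eta^{-3}\|G\|$. As $K^Z=\eta^{-10^4}$, this proves (C) with room to spare.

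Now replace $\Sigma_\eta$ by $\eta'm(\eta)+i\kappa'$ on $X'$, and by zero on $B$. This change is $\prec\eta^{6/5}$. Lemmas~\ref{lem:pert} and~\ref{lem:reset}, with $e\prec\eta^{1/5}$, produce a $b_0$-good state. The total change $W'$ made after the end of the flow is still $\prec\eta^{6/5}$. The two norm bounds follow from \eqref{eq:res}.

By \eqref{eq:res}, $W'$ changes both $\eta^{1/2}\Psi_\eta$ and each block $\Psi_{\eta,x}$ by $\prec\eta^{1/5}$. It therefore suffices to estimate $\Psi_\eta$, which we do with Theorem~\ref{thm:flow}(v). The last bound in \eqref{eq:wave} is immediate. For the first one take $f=K\rho$. By \eqref{eq:cons},
\[
f_\eta=1_{X'}\rho+K\vartheta\,\tau\Phi(1),
\]
and the second term is $\prec\eta^{1/5}$. For the second bound take $f=f^{X'}$. Then $f_\eta=1_{X'}$, and Proposition~\ref{prop:series}(i) gives
\[
\eta'\,\Psi^*f\Psi\leq\eta'\|1_{X'}\Psi\|^2+\eta\,\Psi^*\widehat\Phi(1)\Psi\lesssim\Lambda\,\sq+\eta^{1/20}.\qedhere
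\]
\end{proof}

\section{Stability of the Weyl-Titchmarsh function under weak disorder}\label{sec:stab}

\subsection{The main stability result}

\begin{theorem}\label{thm:stab}
Let $\lambda$ be small and $E\in I$. There are $\kappa_n\downarrow0$ and $N_n\geq\kappa_n^{-3}$ with the following property. Let $H$ be the operator \eqref{eq:H} on the torus of side $N_n$. With probability tending to one as $n\to\infty$, there are a set $X$ with $|X|\geq N_n^3/2$ and a block-diagonal $\Sigma$ with $\Im\Sigma\geq\kappa_n/2$ and $\|\Sigma\|\leq2\kappa_n$, such that $G=(H-E-J^*\Sigma J)^{-1}$ exists and
\begin{equation}\label{eq:stab}
\|J_xGJ_x^*-m^0\|_2\leq\lambda^{1/10}\qquad\text{for all }x\in X .
\end{equation}
\end{theorem}

We first show that this implies the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:stab}]
Choose a non-negative unit vector $\mathsf e\in\hh$ which vanishes outside a small ball and outside $\{u>0\}$. Then $\langle\mathsf e,\rho^0\mathsf e\rangle\geq3c_0>0$ for all $E\in I$, and we may assume $\lambda^{1/10}\leq c_0$. Let $\mathsf e_x\in\hh^X$ be its copy at $x$, and $\varphi_x:=J_x^*\mathsf e$. In this proof constants may depend on $\lambda$.

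We drop the index $n$, and put $G_0:=(H-E-i\kappa)^{-1}$, $M_0:=JG_0J^*$ and $F:=\kappa GJ^*$. Since $\|M\|\leq2/\kappa$, the operator $(H-E)F=\kappa J^*(1+\Sigma M)$ has norm $O(\kappa)$. For $t\geq1$ let $P$ be the spectral projection of $H$ onto $[E-\kappa/t,E+\kappa/t]$. Let $Q$ project onto the range of $F^*P$. Then $PF(1-Q)=0$, and therefore
\[
\sum_{x\in X}\|F(1-Q)\mathsf e_x\|^2\lesssim\kappa^2\,Y,\qquad
Y:=N^3+\tr\big[1_{\kappa/t<|H-E|\leq1}\,(H-E)^{-2}\big].
\]
The variables $\tr P$ and $Y$ depend only on $H$. By Lemma~\ref{lem:wegner}, $\E[\tr P]\lesssim N^3\kappa/t$ and $\E[Y]\lesssim N^3t/\kappa$.

For $\delta\leq c_0$ let $S$ be the set of those $x\in X$ for which $\Im\langle\varphi_x,G_0\varphi_x\rangle=\kappa\|G_0^*\varphi_x\|^2\leq\delta$. We use \eqref{eq:stab} and $G-G_0=G_0(J^*\Sigma J-i\kappa)G$. For $x\in S$ they give
\[
c_0\leq|\langle\mathsf e_x,(M-M_0)\mathsf e_x\rangle|\leq|\langle\mathsf e_x,(M-M_0)Q\,\mathsf e_x\rangle|+C(\delta/\kappa)^{1/2}\|F(1-Q)\mathsf e_x\| .
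\]
Since $\|(M-M_0)Q\|_1\lesssim\kappa^{-1}\tr P$, summation yields
\[
|S|\lesssim\kappa^{-1}\tr P+(\delta\kappa N^3Y)^{1/2}.
\]
The right side has expectation $\lesssim N^3(t^{-1}+\sqrt{\delta t})$. Choose first $t$ large and then $\delta$ small. By translation invariance on the torus,
\[
\P\{\Im\langle\varphi_0,G_0\varphi_0\rangle>\delta\}\geq1/4\qquad\text{for large }n .
\]

With probability tending to one, the couplings on the torus are bounded by $\log N$. Since $N\geq\kappa^{-3}$, the Combes-Thomas estimate and the resolvent identity with a cutoff allow us to replace $G_0$ by the resolvent of $H_{\lambda,\omega}$, with an error which tends to zero. For almost every $E$ the boundary value in \eqref{eq:main} exists and is finite almost surely. By Fatou's lemma, \eqref{eq:main} holds at $x=0$ with probability at least $1/4$. By ergodicity it holds almost surely at some $x$. Fubini's theorem gives the second assertion. The first one follows because the boundary value is $\pi$ times the density of the AC part of the spectral measure of $\varphi_x$.
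\end{proof}

\subsection{The construction on all scales}

Let $\sS:=2^{30}$ and $\sA:=100\,\sS$. The integer $j_0$ is chosen large compared with $\sA$. Note that $j_0$ steps $\eta\mapsto\eta'$ square the scale. Let $\eta_0$ be the first of the numbers $\lambda^2,\lambda^4,\lambda^8,\dots$ which is at most $\lambda^{60/\alpha}$. We set
\[
\eta_{n+1}:=\eta_n^{2\sS},\qquad R_n:=\eta_n^{-2},
\]
and let $d_n$ be the value of $2\cL L$ at the scale $\eta$ for which $\eta'=\eta_{n+1}$. (From here on $R_0$ has this new meaning.) A constant $b_1\geq b_0$ will be fixed at the end of Subsection~\ref{sub:defects}.

We define random configurations $(X_n,v^n)$ by local rules. The rules make sense on $\Z^3$ and on all sufficiently large tori. Initially all sites are active, and the $v^0_x$ are iid centered Gaussians of variance $\lambda^2-\eta_0$. Let $\beta^n_x$ be independent Brownian motions. The \emph{history} of $x$ at level $n$ is $(v^0_x,\beta_x^0,\dots,\beta_x^{n-1})$.

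\begin{itemize}
\item[1.] A site is \emph{regular} at level $n$ if, on the cube of radius $R_n$ around it, $(X_n,v^n)$ agrees up to translation with the configuration of a $b_1$-good state with parameters $\eta_n$ and $\kappa=\eta_n^{6/5}$. (This event is a projection of a Borel set, hence universally measurable.)
\item[2.] A site $x$ is \emph{flagged} if for some box $Q$, possibly empty, the conditional probability that $x$ is irregular, given the histories outside $Q$, exceeds $\eta_n^{\sA/2}$. In particular, irregular sites are flagged.
\item[3.] The set $X_{n+1}$ is obtained from $X_n$ by closing all sites within distance $d_n$ of a flagged site. To $v^n_x$ we add $\beta^n_x(\eta_n-\eta_{n+1})$ if $x\in X_{n+1}$, and $\beta^n_x(\eta_n)$ if $x\in X_n\setminus X_{n+1}$.
\end{itemize}

By induction, the configuration at a site depends only on the histories within distance $R_n$. Regularity and flags depend on those within distance $2R_n$. The set $X_{n+1}$ is determined before the $\beta^n_x$ are used. Hence, for real $t_x$,
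\[
\exp\Big(i\sum_xt_xv_x^n-\frac{\eta_n}2\sum_{x\in X_n}t_x^2\Big)
\]
is a martingale in $n$. This has the following consequence.
\begin{equation}\label{eq:law}
\parbox{0.85\textwidth}{Adding independent centered Gaussians of variance $\eta_n$ to $v^n$ on $X_n$ produces iid centered Gaussians of variance $\lambda^2$.}
\end{equation}

\begin{proposition}\label{prop:msa}
For all $n$, a given site is irregular at level $n$ with probability at most $\eta_n^{\sA}$.
\end{proposition}

For $n=0$ we work on the torus of side $\lceil\eta_0^{-3}\rceil$. We start from Proposition~\ref{prop:init} and apply Theorem~\ref{thm:step}, with $B=\emptyset$, and Lemma~\ref{lem:cheeger} a bounded number of times. The probability of failure is smaller than any power of $\lambda$. The next subsection contains the induction step.

\subsection{The removal of defects}\label{sub:defects}

Assume the claim at level $n$, and work on the torus of side $N=\lceil\eta_{n+1}^{-3}\rceil$. We show that, with probability at least $1-\eta_{n+1}^\sA$, the entire configuration at level $n+1$ belongs to a $b_1$-good state. All its sites are then regular.

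\paragraph{A reference configuration.}
Boxes intersect a cube of radius $2R_n$ in $O(R_n^6)$ different ways. By Markov's inequality, a site is flagged with probability at most $\eta_n^{\sA/2-13}$. Flags more than $4R_n$ apart are independent. Let $k:=10\,\sS$. The probability of $k$ flags which are pairwise that far apart is at most
\[
\big(N^3\eta_n^{\sA/2-13}\big)^k\leq\eta_n^{250\,\sS^2}\leq\eta_{n+1}^{\sA+1}.
\]
Fix histories for which this does not occur, and let $F$ be the set of flagged sites. Its $2R_n$-neighborhood is covered by fewer than $k$ cubes of radius $6R_n$. Repeatedly replace two boxes at distance at most $5R_n$ by the smallest box containing both. We arrive at fewer than $k$ boxes with sides $O(R_n)$ and mutual distances larger than $5R_n$.

Resample the histories in these boxes. The regularity of a given site depends on at most one of the boxes. A flagged site is now irregular with probability at most $\eta_n^\sA$, because all the histories on which it depends were resampled. Any other site is irregular with probability at most $\eta_n^{\sA/2}$, by the definition of flags. So some outcome makes all sites regular, and we fix one. By Lemma~\ref{lem:glue}, the corresponding \emph{reference configuration} belongs to a good state. It differs from $(X_n,v^n)$ only on the $R_n$-neighborhood $D$ of the boxes. Let $\cA$ be the union of the unit cubes which meet $\supp u_x$ for some $x\in D$.

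We evolve the reference state from $\eta_n$ to $\eta_{n+1}$ by $31j_0$ applications of Lemma~\ref{lem:cheeger} and Theorem~\ref{thm:step}, using successive increments of the $\beta^n_x$. In the first $30j_0$ steps we take $B=\emptyset$. They end at the scale $\eta_*:=\eta_n^\sS$. In each of the last $j_0$ steps, $B$ consists of the active sites within distance $2\cL L$ of $F$. This is allowed, since $|B|\lesssim(\cL L)^3$ and $\lambda^{-3}\leq K^{1/20}$.

All these steps succeed w.o.p. At the end, the active set of the reference state is $X_{n+1}$, and its couplings agree with $v^{n+1}$ outside $D$. The true operator is thus a perturbation of a good one by a potential supported in $\cA$. This potential may be in sharp resonance at the energy $E$. The next lemma bounds the mass of every wave coming from $\cA$ by its current, and shows that the wave is spread out.

\begin{lemma}\label{lem:heal}
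Let $\eta=\eta_{n+1}$, and let $G$ belong to the final reference state. Then w.o.p.\ $JG1_\cA$ differs negligibly from an operator $\Psi$ of rank $r\leq\eta^{-1/1000}$ such that, for some $\theta\in(0,\eta^{10\sA}]$ and all $x$,
\begin{equation}\label{eq:inv}
\sn\leq\Lambda^2\sq+\theta,\qquad\Psi_x^*\Psi_x\leq\eta^{1/5}(\sn+\theta).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\eta$ denotes the current scale. Consider the state after the first of the last $j_0$ steps. Applying \eqref{eq:res} and \eqref{eq:ward} once between the scales $\eta_n$ and $\eta_*$, and then Theorem~\ref{thm:step}, we get $\|G\|\lesssim\eta_*^{-10}\eta_n^{-Z}$.

Let $\cA_j$ be the $j$-neighborhood of $\cA$. The sites near $\cA$ are now closed. So functions in the range of $G^*J^*$ solve the Schr\"odinger equation without absorption on $\cA_j$ for $j\leq\cL^2+1$. Suppose that such a solution has mean zero on each cube of a subdivision of $\cA_j$ into cubes of side $c\cL^{-1/2}$. By the Poincar\'e and Caccioppoli inequalities, its norm on $\cA_j$ is at most half its norm on $\cA_{j+1}$. Imposing this for all $j\leq\cL^2$ takes $r\lesssim\cL^{10}R_n^3$ linear conditions, and $r\leq\eta_*^{-1/1000}$. Hence there is a projection $P$ of rank $r$ such that $JG1_\cA(1-P)$ is negligible. By Theorem~\ref{thm:step} it stays negligible in the remaining steps. We put $\Psi:=JG1_\cA P$.

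At this point \eqref{eq:inv} holds trivially with $\theta=\eta_*^{-25-3Z/\sS}$. We claim that each further step preserves \eqref{eq:inv}, with $\theta'=\eta^{1/40}\theta$. Indeed, the wave $\Psi(\sn+\theta)^{-1/2}$ satisfies the assumptions of Theorem~\ref{thm:step}, because it is negligible outside $B$ by Lemma~\ref{lem:decay}. With $\delta:=\eta^{1/30}$, the bounds \eqref{eq:wave} read
\[
\sq\leq\sq'+\delta(\sn+\theta),\qquad\sn'\leq C\Lambda\sq+\delta(\sn+\theta),\qquad\Psi_x'^*\Psi'_x\leq\eta^{1/4}(\sn+\theta).
\]
Insert $\sn+\theta\leq\Lambda^2\sq+2\theta$. The first inequality gives $\sq\leq2\sq'+4\delta\theta$. The second then gives $\sn'\lesssim\Lambda\sq'+\Lambda\delta\theta$. Since $\sq'\lesssim\sn'$, the third gives $\Psi_x'^*\Psi'_x\lesssim\eta^{1/4}(\Lambda^2\sn'+\theta)$. This proves the claim.

After $j_0-1$ steps, $\theta$ has been multiplied by at most $\eta_*^{(j_0-1)/40}$. Since $3Z/\sS\leq10^{-4}j_0$, we end with $\theta\leq\eta_*^{j_0/50}=\eta_{n+1}^{j_0/100}$, provided $j_0$ is large.
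\end{proof}

\paragraph{Return to the true potential.}
From now on $\eta=\eta_{n+1}$. Let $Y$ be the true potential minus the reference potential, and let $\widetilde G:=(G^{-1}+Y)^{-1}$, with the same $\Sigma$.

We first bound $\widetilde G$. Let $H$ be the operator whose couplings complete $v^{n+1}$ as in \eqref{eq:law}. By Lemma~\ref{lem:wegner} and Gaussian tail bounds, the following hold outside an event of unconditional probability $O(\eta^{\sA+1})$: one has $\dist(E,\sigma(H))\geq\eta^{\sA+11}$ and $|v_x^{n+1}|\leq\cL$, and the added Gaussians are at most one in modulus. Suppose $\|\psi\|=1$ and $\|(G^{-1}+Y)\psi\|=\epsilon$. Taking imaginary parts gives $\kappa\|J\psi\|^2\leq\epsilon$. Hence $\|(H-E)\psi\|\lesssim\epsilon+(\epsilon/\kappa)^{1/2}$. It follows that $\widetilde G$ exists and that $\|\widetilde G\|\leq\eta^{-3\sA}$. We have
\begin{equation}\label{eq:tmatrix}
\widetilde G=G-G\,\mathsf T\,G,\qquad\mathsf T:=Y-Y\widetilde GY,\qquad\mathsf TG=Y\widetilde G .
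\end{equation}

Let $\Psi$ be as in Lemma~\ref{lem:heal}, and put $\Psi_\circ:=\Psi(\sn+\theta)^{-1/2}$. Up to a negligible error,
\[
M-\widetilde M=\Psi\,\mathsf T\,\Psi^T=\Psi_\circ\,\mathsf T_\circ\,\Psi_\circ^T,\qquad
\mathsf T_\circ:=(\sn+\theta)^{1/2}\,\mathsf T\,\big((\sn+\theta)^{1/2}\big)^T .
\]
By \eqref{eq:ward}, the operator $S=\eta\rho^{1/2}M\rho^{1/2}$ satisfies $S^*S\leq\Im S$. So it is a contraction, and the same holds with $\widetilde M$ in place of $M$. Therefore $\|\sq^{1/2}\,\mathsf T\,(\sq^{1/2})^T\|\leq3$. By \eqref{eq:tmatrix}, the norms of $\mathsf T$, of $\sq^{1/2}\mathsf T$ and of its transpose are at most $\eta^{-4\sA}$. Since $\sn+\theta\leq\Lambda^2\sq+2\theta$, we conclude that $\|\mathsf T_\circ\|\lesssim\Lambda^2$. Moreover, $\eta\|\Psi_\circ\|^2\leq1$ and $\|\Psi_{\circ,x}\|_2^2\leq r\eta^{1/5}$. Hence
\[
\|(\widetilde M-M)_{xy}\|_1\lesssim\Lambda^2r\eta^{1/5},\qquad
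\eta\sum_y\|(\widetilde M-M)_{xy}\|_2^2\lesssim\Lambda^4r\eta^{1/5},\qquad
\eta\|\widetilde M-M\|\lesssim\Lambda^2 .
\]
So $\widetilde M$ is close to $M$, and the error in self-consistency is at most $\eta^{2/11}$.

It remains to check the decay in (C). By Lemma~\ref{lem:decay}, the blocks of $G$ are at most $\eta^{10Z}$ beyond some distance $CL$. The set $\cA$ consists of fewer than $k$ pieces of diameter at most $L$. Group them into clusters of diameter $O(L)$ which are more than $CL$ apart. On ${\rm L}^2(\cA)$, the operator $1+1_\cA GY$ is block-diagonal with respect to the clusters up to an error $\eta^{9Z}$. Its inverse $1-1_\cA\widetilde GY$ has norm at most $\eta^{-Z}$. So $\mathsf T$ is block-diagonal up to an error $\eta^{6Z}$. The decay now follows from \eqref{eq:tmatrix}.

By Lemmas~\ref{lem:pert} and~\ref{lem:reset}, $(X_{n+1},v^{n+1})$ is the configuration of a $b_1$-good state. The final reference state is $b_0$-good, whatever constant the gluing produced. So $b_1$ depends only on $b_0,k,u,I$ and $\alpha$, and this is how we fix it. The exceptional probabilities add up to less than $\eta^\sA$. This proves Proposition~\ref{prop:msa}.\qed

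\subsection{Section summary}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $\kappa=\kappa_n:=\eta_n^{6/5}$ and $N_n:=\lceil\eta_n^{-4}\rceil$. By Proposition~\ref{prop:msa} and Lemma~\ref{lem:glue}, with probability tending to one $(X_n,v^n)$ belongs to a good state. Keep $\kappa$ fixed. Apply Lemma~\ref{lem:cheeger} and Theorem~\ref{thm:step}, with $B=\emptyset$, as long as $\vartheta\leq K^{-2}$. After a bounded number of steps we reach a good state with $K^{-2}<\vartheta\leq1$.

Now take $\tau=1$ on all of $X$. By \eqref{eq:cons}, $\vartheta\Phi(1)=\rho-\Phi(\rho)$. So the series \eqref{eq:hat} telescopes, and $\eta\widehat\Theta(1)\leq\rho/\vartheta\leq K^2\rho$. By \eqref{eq:schur}, $\|\Phi\|\leq1-c\vartheta$, which gives $\|\widehat h_x\|_2\lesssim\Lambda^{15}K^2\eta^{-1/4}$. Thus \eqref{eq:flowhyp} holds, and Theorem~\ref{thm:flow} applies. At the end of the flow all variance has been revealed. By \eqref{eq:law} the couplings are iid Gaussians of variance $\lambda^2$. Theorem~\ref{thm:flow}(i) gives $\|\Sigma_\eta-i\kappa\|\leq\kappa/2$ and, together with (A), the bound \eqref{eq:stab}.
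\end{proof}

\section{Extensions and limitations}

The operator $-\Delta+\lambda\sum_x\omega_xu(\cdot/a-x)$ is unitarily equivalent to $a^{-2}H_{\lambda a^2,\omega}$. So for any amplitude $\lambda$, its AC spectrum contains $a^{-2}I$ once the correlation length $a$ is small enough.

Several questions remain outside the present argument. The Gaussian law is used to realize the disorder as a Brownian flow. The restriction to three dimensions, rather than $d\geq3$, makes the local Green function a Hilbert-Schmidt operator. We do not prove that the spectrum in $I$ is purely AC, since the rank-one arguments available on lattices do not apply. Finally, $\lambda_0$ depends on $I$, so the conjecture that all high energies are delocalized at fixed $\lambda$ is not settled here.

\appendix

\section{Appendix: The initial scale}\label{app:init}

\begin{proposition}\label{prop:init}
For $\eta=\lambda^2$ and $\kappa=\eta^{6/5}$ there is an admissible state with $X=\T$ and $v=0$.
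\end{proposition}

\begin{proof}
We take $\mu_x=m^0$ and verify the assumptions of Lemma~\ref{lem:reset}. Here $\ell=1/(\Lambda\eta)$ and $L=\Lambda/\eta$. We may work on $\R^3$, because Step~1 shows that periodization has a negligible effect.

Let $e(p):=p^2-E$ and $w_p(r):=u(r)^{1/2}e^{ip\cdot r}$, and let $W_p:=|w_p\rangle\langle w_p|$. Points of the sphere $\{e=0\}$ are denoted by $\nu$, and $d\nu$ is the measure $\pi(2\pi)^{-3}\delta(e(p))\,dp$. Then $\rho^0=\int W_\nu\,d\nu$. The function $s(p):=\langle w_p,m^0w_p\rangle$ is bounded and Lipschitz, and
\[
\gamma(\nu):=\Im s(\nu)=\int|\langle w_\nu,w_{\nu'}\rangle|^2\,d\nu'\geq c .
\]
In the Bloch decomposition, the fiber at $k\in[-\pi,\pi]^3$ is $\ell^2(k+2\pi\Z^3)$. On it $-\Delta-E$ acts as multiplication by $e(p)$, and $J$ maps the basis vector at $p$ to $w_p$. Let $d(k)$ be the minimum of $|e(p)|$ over the fiber.

\emph{Step 1: the absorption is effective.} Suppose that $\rho^0$ annihilates a finite linear combination of the $w_\nu$. This vector is then orthogonal to all $w_\nu$, so it vanishes, and so do its coefficients. By compactness, the matrix $\langle w_p,\rho^0w_{p'}\rangle$ is uniformly positive on those momenta of a fiber for which $|e(p)|\leq c$. Hence
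\[
\|\psi\|^2\lesssim\langle J\psi,\rho^0J\psi\rangle+\|(-\Delta-E)\psi\|^2 .
\]
For $\psi=G\phi$, current conservation turns this into $\eta\|G\phi\|^2\lesssim\Im\langle\phi,G\phi\rangle+\eta\|\phi\|^2$. This implies $\|G\|\lesssim1/\eta$ and $\Phi(1)\lesssim\rho+\eta$. The Combes-Thomas estimate gives decay of $G$ at the rate $c\eta$, and so (C). On the fibers we obtain
\begin{equation}\label{eq:fiber}
\|G(k)\|_2\lesssim(\eta+d(k))^{-1}.
\end{equation}
All this remains true if $\kappa$ is replaced by zero.

\emph{Step 2: the bounds \emph{(B)}.} By Plancherel's theorem $\|h_x\|_1\lesssim1/\eta$, and then $\tr\rho_x\lesssim1$ by \eqref{eq:ward}. Use as coordinates $e(p)$, $e(p+q)$ and the azimuth around $q$. The volume element is $(4|q|)^{-1}$ times the product of their differentials. So
\begin{equation}\label{eq:shell}
\int_{|p|\leq C}\frac{dp}{(\eta+|e(p)|)(\eta+|e(p+q)|)}\lesssim\frac{\cL^2}{|q|}.
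\end{equation}
By \eqref{eq:fiber}, the Fourier transform of $h_x$ is therefore $O(\cL^2/|q|)$ on $[-\pi,\pi]^3$. Hence $\|h_x\|_2\lesssim\cL^2$.

\emph{Step 3: reduction to a Fourier multiplier.} Let $G^0$ be multiplication by $g(p):=(e(p)-\eta s(p))^{-1}$. Call $k$ exceptional if two momenta in its fiber have $|e(p)|\leq\eta^{1/2}$. The same coordinates show that exceptional $k$ contribute $O(\eta^{1/2}\cL)$ to $\int(\eta+d)^{-1}dk$, and $O(\eta^{1/2})$ to $\eta\int(\eta+d)^{-2}dk$.

Removing $\kappa$ changes $G(k)$ by $O(\vartheta/(\eta+d(k)))$ in Hilbert-Schmidt norm. After its removal,
\[
G-G^0=(1+\eta GS)\,\eta\,G^0SG^0,
\]
where $S$ is the part of $J^*m^0J$ which is off-diagonal in $p$. If $k$ is not exceptional, every term of $G^0SG^0$ contains a factor $g(p)=O(\eta^{-1/2})$. Altogether, $\|G(k)-G^0(k)\|_2\lesssim\eta^{1/5}/(\eta+d(k))$ for such $k$.

In the shell $|e|\leq\eta^{1/2}$ we replace $s(p)$ and $W_p$ by their values at the radial projection $\nu$ of $p$. The relative error is $O(\eta^{1/2})$. There $\int de/(e-\eta s)=i\pi+O(\eta^{1/2})$, while outside the shell $|g-1/e|\lesssim\eta/e^2$. It follows that $\|m_x-m^0\|_2\lesssim\eta^{1/5}\cL$. This gives (A) and the required bound on $m-\mu$. It also follows that $\Phi$ and $\eta\Xi$ change by $O(\eta^{1/5})$ in norm if $M_{xy}$ is replaced by
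\[
\int e^{ip\cdot(x-y)}\,g_1(p)\,W_\nu\,\frac{dp}{(2\pi)^3},\qquad g_1(p):=\frac{1_{|e(p)|\leq\eta^{1/2}}}{e(p)-\eta s(\nu)} .
\]

\emph{Step 4: the linear Boltzmann operator.} After this replacement, $\Phi$ acts on a Fourier mode $(e^{iq\cdot x}A)_x$ through
\[
A\longmapsto\eta\sum_{n\in\Z^3}\int\overline{g_1(p')}\,g_1(p)\,W_{\nu'}AW_\nu\,\frac{dp}{(2\pi)^3},\qquad p':=p+q+2\pi n .
\]
For $\eta\Xi$ the complex conjugation is absent. By \eqref{eq:shell}, the terms with $|q+2\pi n|>\eta^{3/4}$ are $O(\eta^{1/5})$. In the remaining term $e(p')=e(p)+2\nu\cdot q+O(\eta^{5/4})$. Up to an error $O(\eta^{1/5})$, we may set $\nu'=\nu$, extend the integration over $e$ to $\R$, and use residues. For $\Xi$ both poles lie in the upper half plane, so $\|\eta\Xi\|\lesssim\eta^{1/5}$. For $\Phi$ and $|q|\leq\eta^{3/4}$ we obtain
\[
\Phi_q(A):=\int\frac{W_\nu\,\langle W_\nu,A\rangle}{\gamma(\nu)-i\,\nu\cdot q/\eta}\,d\nu .
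\]
Clearly $0\leq\Re\Phi_q\leq\Phi_0$ and $\Phi_0(\rho^0)=\rho^0$. The non-zero spectrum of $\Phi_0$ is that of the integral kernel $|\langle w_\nu,w_{\nu'}\rangle|^2/\sqrt{\gamma(\nu)\gamma(\nu')}$ on the sphere. This kernel is continuous, non-negative, and positive near the diagonal. It has the positive eigenfunction $\sqrt\gamma$ with eigenvalue one. By the Perron-Frobenius theorem, $1-\Re\Phi_q\geq c\,\Pi^\perp$, where $\Pi$ now projects onto $\rho^0$. Furthermore,
\[
\langle\rho^0,(1-\Re\Phi_q)\rho^0\rangle=\int\frac{\gamma\,(\nu\cdot q)^2}{\eta^2\gamma^2+(\nu\cdot q)^2}\,d\nu\gtrsim\min(1,q^2/\eta^2).
\]
By the triangle inequality for the non-negative form $1-\Re\Phi_q$, its value at $A=g\rho^0+\Pi^\perp A$ is at least
\[
c\,\|\Pi^\perp A\|_2^2+c\min(1,q^2/\eta^2)\,|g|^2 .
\]
The symbol of $(\ell/R)^2\cD_R$ is $O(\min(1,\ell^2q^2))$, and $\ell\leq1/\eta$. This proves (D$'$), with an additive error $O(\eta^{1/6})$.
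\end{proof}

\section{Appendix: Three standard tools}

\begin{lemma}\label{lem:schur}
The implication \eqref{eq:schur} holds.
\end{lemma}

\begin{proof}
Consider the analytic family of maps $A\mapsto a^{-z}\,\Theta(a^zAa^z)\,a^{-z}$. For $\Re z=\frac12$, the Cauchy-Schwarz inequality bounds it by $\gamma$ with respect to the operator norm. For $\Re z=-\frac12$, duality and time reversal give the same bound with respect to the trace norm. Interpolation gives the claim at $z=0$. The proof for $\Xi$ is identical.
\end{proof}

\begin{lemma}\label{lem:mart}
Let $Y_t=\sum_z\int_0^t\cX_z\,d\beta_z$, for $t\leq\eta$, with adapted integrands.
\begin{enumerate}
\item Suppose that $Y$ takes values in a Hilbert space, with quadratic variation $\langle Y\rangle_\eta\leq\eta^{-C}$. Then w.o.p.\ $\|Y_t\|^2\leq\cL^3(\langle Y\rangle_t+\eta^Z)$ for all $t$.
\item Suppose that the $\cX_z$ are Hilbert-Schmidt operators. Let $\sum_z\cX_z^*\cX_z$ and $\sum_z\cX_z\cX_z^*$ have norm at most $\varsigma(t)$ and trace at most $\eta^{-C}\varsigma(t)$, with a deterministic function $\varsigma$. Then w.o.p.\ $\sup_t\|Y_t\|^2\leq\cL^4\int_0^\eta\varsigma(t)\,dt$.
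\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \cite{KS91}, a continuous martingale in a Hilbert space can be replaced by one in $\R^2$ with the same norm and quadratic variation. Hence $\P\{\exists t:\|Y_t\|\geq a,\ \langle Y\rangle_t\leq s\}\leq4e^{-a^2/(4s)}$. Apply this to dyadic values of $s$.

(ii) This is the noncommutative Khintchine argument. By dilation we may assume that the $\cX_z$ are self-adjoint. By It\^o's formula, the drift of $\tr Y^{2q}$ is at most $q(2q-1)\tr(Y^{2q-2}\sum_z\cX_z^2)$. For $q=\lceil\cL^2\rceil$ we have $\|\sum_z\cX_z^2\|_q\lesssim\varsigma$. H\"older's inequality then gives $(\E\|Y_\eta\|_{2q}^{2q})^{1/q}\lesssim q\int\varsigma$. Doob's inequality completes the proof.
\end{proof}

\begin{lemma}[Wegner estimate]\label{lem:wegner}
Let $H$ be the operator \eqref{eq:H} on the torus of side $N$, with $\lambda\leq1$. For intervals $I'\subset(-\infty,1+\sup I]$ one has $\E[\tr1_{I'}(H)]\lesssim\lambda^{-1}|I'|N^3$.
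\end{lemma}

\begin{proof}
We follow \cite{CH94}, and use the spectral averaging bound proved there. For self-adjoint $H_0$ and any $\phi$, it reads
\[
\int_\R\big\|1_{I'}(H_0+su_x)\,u_x^{1/2}\phi\big\|^2\,ds\leq|I'|\,\|\phi\|^2 .
\]
Let $e_{y,j}$ be the Neumann eigenfunctions of the unit cube at $y$, with eigenvalues $\epsilon_j$. Let $a_y$ be $2+\sup I$ plus the supremum of the modulus of the potential on that cube. Neumann bracketing gives
\[
\tr1_{I'}(H)\leq\sum_y\sum_{j:\,\epsilon_j<a_y}a_y\|1_{I'}(H)e_{y,j}\|^2\lesssim\sum_{y,j}\frac{a_y^3}{(1+\epsilon_j)^2}\,\|1_{I'}(H)e_{y,j}\|^2 .
\]
By the covering condition, $e_{y,j}$ is a sum of boundedly many vectors $u_x^{1/2}\phi$ with $\|\phi\|\lesssim1$. For each of them we integrate first over $\lambda\omega_x$. The supremum over this variable of $a_y^3$ times its Gaussian density has expectation $O(1/\lambda)$. Finally, $\sum_j(1+\epsilon_j)^{-2}<\infty$.
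\end{proof}

\end{document}
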